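# The asymptotic Dirichlet problem for harmonic maps from the hyperbolic plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Hadamard manifold of curvature at most $-1$. We prove that every nonconstant continuous map $S^1\to\partial X$ is the boundary value of a harmonic map $\mathbb H^2\to X$. For pinched curvature, the constant maps are exactly the ones that do not extend. We also prove that every orientation-preserving circle homeomorphism, quasisymmetric or not, extends to a harmonic diffeomorphism of $\mathbb H^2$. This extension can be chosen with square-integrable Beltrami differential, which answers a question of Diaf, Marković and Mesbah.

## 1. Introduction

We identify $\mathbb H^2$ with the disc $\mathbb D$ with metric $\rho^2|dz|^2$, where $\rho=2/(1-|z|^2)$. Let $X$ be a Hadamard manifold, and give $\overline X=X\cup\partial X$ the cone topology. The *asymptotic Dirichlet problem* asks which continuous maps $\varphi:S^1\to\partial X$ have a *harmonic extension*, that is, a continuous extension $\overline{\mathbb D}\to\overline X$ mapping $\mathbb D$ harmonically into $X$. For hyperbolic spaces the problem is posed for continuous data in, for example, [Do], [DT] and [M1, §1.1].

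### Previous results

- Li and Tam [LT] solved the problem between real hyperbolic spaces for $C^1$ data with nowhere vanishing differential. They also showed that solutions need not be unique. See Akutagawa [Ak], Donnelly [Do] and, for certain singular data, Shi–Tam–Wan [STW].
- Marković [M2] proved Schoen's conjecture: every *quasisymmetric* circle homeomorphism extends to a quasiconformal harmonic diffeomorphism.
- Benoist and Hulin [BH] treated quasi-isometric and coarse embeddings between pinched Hadamard manifolds. The most general existence results I know are those of Tošić [To] and Riestenberg–Smillie [RS]. They require a coarsely Lipschitz extension satisfying a uniform non-collapsing or stability condition.
- Diaf, Marković and Mesbah [DMM] proved that a quasisymmetric homeomorphism is Weil–Petersson exactly when its quasiconformal harmonic extension has Beltrami differential $\mu\in L^2(\mathbb H^2)$. They asked whether $\mu\in L^2(\mathbb H^2)$ forces a harmonic map to be quasiconformal. Martin and Yao [MY] have since shown that any finite-distortion homeomorphism with $|\mu|^2/(1-|\mu|^2)\in L^1(\mathbb H^2)$ has Weil–Petersson boundary values.

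All these existence results need regularity or quantitative control of the data. To my knowledge, existence was open even for general homeomorphisms $S^1\to\partial\mathbb H^2$.

### New results

**Theorem A.** *Let $X$ be a complete simply connected Riemannian manifold with sectional curvature at most $-1$. Every nonconstant continuous map $\varphi:S^1\to\partial X$ has a harmonic extension, and in fact infinitely many. If the curvature is also bounded below, constant maps have no harmonic extension.*

Thus for maps from $\mathbb H^2$ to $\mathbb H^n$, or to any pinched Hadamard manifold, the problem is solvable if and only if $\varphi$ is nonconstant. The map $\varphi$ may be space-filling, or constant on an arc.

**Theorem B.** *Let $\varphi$ be any orientation-preserving homeomorphism of $S^1$, and let $\varepsilon>0$. Then $\varphi$ extends to a homeomorphism $\Phi$ of $\overline{\mathbb D}$ which is a harmonic diffeomorphism of $\mathbb H^2$ and satisfies*
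$$\int_{\mathbb D}|\mu_\Phi|^p\,\rho^2\,dx\,dy<\varepsilon\qquad(1\le p<\infty).$$

So the existence of a harmonic diffeomorphic extension does not depend on quasisymmetry. If $\varphi$ is not Weil–Petersson, then $\Phi$ cannot be quasiconformal, so the question of [DMM] has a negative answer. Without quasiconformality, the condition $\mu\in L^2$ places no restriction at all on the boundary homeomorphism.

### Method

Both proofs deform the domain. Attaching thin fingers to a disc changes the boundary correspondence at will while hardly changing the interior (§3). For Theorem B we combine this with polynomial approximation of the Hopf differential (§4).

For Theorem A we inscribe an infinite ideal triangulation in the loop and assign a wide Euclidean strip to each edge. We choose the widths so that the glued surface is a disc with the correct boundary correspondence (§5). Harmonic maps spanning single triangles (§6) then fit together with summable errors (§7).

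Several ideas have precedents:

- Thin fingers are used by Forstnerič–Wold [FW].
- Runge approximation is used to build proper harmonic maps into $\mathbb R^2$ by Alarcón–Gálvez [AG].
- The surgery in §5 is in the spirit of Bishop's quasiconformal folding [Bi].
- Comparing harmonic maps with pleated surfaces goes back to Minsky [Mi].
- Harmonic maps asymptotic to ideal polygons in $\mathbb H^2$ and $\mathbb H^3$ appear in [HTTW] and [GS].
- Correcting an approximate solution by a potential is as in Ding–Wang [DW].

The proofs use that the domain has dimension two. We make no claim about higher-dimensional domains.

## 2. Conventions and standard facts

Write $D_r=\{|z|<r\}$. We identify $S^1$ with $\mathbb T=\mathbb R/\mathbb Z$, and $\arg$ takes values in $\mathbb T$. A *monotone map* is a continuous degree-one circle map with a nondecreasing lift. We use the same letter for a chosen lift, and $\|\lambda-m\|$ denotes the uniform distance between lifts. Every monotone map is a uniform limit of smooth diffeomorphisms.

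We use these facts about harmonic maps from surfaces to Hadamard manifolds [HKW, SY].

**(H1)** On a bounded Lipschitz planar domain, Lipschitz boundary data have an energy-minimizing harmonic extension. It is smooth inside and continuous up to the boundary.

**(H2)** The distance between two harmonic maps is subharmonic. So is a convex function of a harmonic map.

**(H3)** In any conformal coordinate, $|f_x|^2+|f_y|^2$ is subharmonic and $|f_x|^2-|f_y|^2-2i\langle f_x,f_y\rangle$ is holomorphic. Locally bounded families of harmonic maps are precompact in $C^\infty_{\rm loc}$.

We also use a standard consequence of quasiconformal compactness [LV].

**(Q)** Fix $K$. If $K$-quasiconformal self-maps of $\mathbb D$ fix $0$ and $1$ and are conformal outside sets whose areas tend to $0$, then they tend to the identity uniformly on $\overline{\mathbb D}$.

## 3. Thin fingers

Let $h$ be a smooth orientation-preserving circle diffeomorphism with a chosen lift, and let $0<r<1$. Define a continuous map $H=H_{r,h}:\overline{\mathbb D}\to\overline{\mathbb D}$ by $H(z)=z/r$ on $\overline D_r$ and
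$$H\big((r+s(1-r))e^{2\pi i\theta}\big)=e^{2\pi i((1-s)\theta+sh(\theta))},\qquad 0\le s\le1.$$
The fibres of $H$ over $S^1$ are disjoint smooth arcs crossing the annulus $r\le|z|\le1$.

Suppose $\lambda,m$ are monotone, with $\|\lambda-m\|\le\epsilon$ and $\|\lambda\circ h-m\|\le\epsilon$. Since $(1-s)\theta+sh(\theta)$ lies between $\theta$ and $h(\theta)$,
$$d\big(\lambda(\arg H(z)),\,m(\arg z)\big)\le\epsilon\qquad(z\neq0).\tag{1}$$

**Lemma 1.** *Fix $h,r$ and $\eta>0$.*

**(a)** *Let $Z\subset S^1$ be finite and nonempty, and put $E=\overline D_r\cup H^{-1}(Z)$. There is a smooth Jordan domain $\Omega\subset\mathbb D$ such that:*

- *$\overline\Omega$ is a neighbourhood of $E$ in $\overline{\mathbb D}$, and meets $S^1$ in one arc around each point of $E\cap S^1$;*
- *$\Omega\setminus D_r$ has Euclidean area less than $\eta$;*
- *the Riemann map $g:\Omega\to\mathbb D$ with $g(0)=0$, $g'(0)>0$ satisfies $|g-H|<\eta$ on $\overline\Omega$.*

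**(b)** *There are a smooth Jordan domain $\Omega'\Subset\mathbb D$ and conformal diffeomorphisms*
$$g:\overline{\Omega'}\to\overline{\mathbb D},\qquad G:[0,L]\times\mathbb T\to\overline{\mathbb D}\setminus\Omega',$$
*with $g(0)=0$ and $G(\{0\}\times\mathbb T)=\partial\Omega'$, with the following property. The extension $\hat g$ of $g$ given by $\hat g(G(y,\theta))=g(G(0,\theta))$ satisfies $|\hat g-H|<\eta$ on $\overline{\mathbb D}$.*

*Proof.* (a) Take smooth domains $\Omega_k$ shrinking to $E$, each consisting of a slightly enlarged $D_r$ and a thin finger around each arc of $H^{-1}(Z)$. By Carathéodory's kernel theorem, their Riemann maps $g_k$ tend to $z/r$ locally uniformly on $D_r$.

Beurling's estimate [Po] gives $\operatorname{diam}g_k(\gamma)\le C_r(\operatorname{diam}\gamma)^{1/2}$ for every curve $\gamma\subset\Omega_k$. Hence $|g_k-H|\to0$ uniformly off the fingers.

Each finger is separated from $0$ by a crosscut of diameter $o(1)$ at its base. The image of this crosscut has diameter $o(1)$, and therefore so does the image of the finger. Since $H$ is continuous and constant on the core of each finger, $|g_k-H|\to0$ uniformly on $\overline{\Omega_k}$.

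(b) Apply (a) with $\eta/3$, choosing $Z$ with gaps of length less than $\eta/3$. For small $\sigma>0$, uniformize the closure of the ring $D_{1+\sigma}\setminus\overline\Omega$ by a map $G$ from $[0,L]\times\mathbb T$, and define $\hat g$ as in the statement.

Let $\xi\in E\cap S^1$. After magnification by $1/\sigma$ at $\xi$, the ring converges smoothly to a straight strip as $\sigma\to0$. The harmonic function $y/L$ converges, locally in $C^1$ up to the boundary, to the bounded harmonic function on the strip with boundary values $0$ and $1$. That function is linear. So the gradient line $G([0,L]\times\{\theta\})$ starting at $\xi$ has diameter $O(\sigma)$.

These short gradient lines cut the ring into cells, one for each closed arc $J$ between consecutive points of $Z$. The cell for $J$ lies within $O(\sigma)$ of $H^{-1}(J)$. On it, $\hat g$ takes values in $g(\partial\Omega\cap H^{-1}(J))$, which is within $\eta/3$ of $J$. Take $\sigma$ small and rescale by $1/(1+\sigma)$. ∎

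## 4. Proof of Theorem B

For an orientation-preserving harmonic diffeomorphism $\Phi$ from a planar domain to $\mathbb H^2$, put
$$e^u=\rho(\Phi)|\Phi_z|,\qquad q=\rho(\Phi)^2\Phi_z\overline{\Phi_{\bar z}}.$$
The Hopf differential $q$ is holomorphic, and
$$\Delta u=e^{2u}-|q|^2e^{-2u},\qquad |\mu_\Phi|=|q|e^{-2u}<1.\tag{2}$$
The pullback metric is $(e^{2u}+|q|^2e^{-2u})|dz|^2+2\operatorname{Re}(q\,dz^2)$.

We use Wan's theorem [Wa]. Let $\Omega$ be a Jordan domain with hyperbolic density $\rho_\Omega$, and let $q$ be holomorphic with $|q|/\rho_\Omega^2$ bounded. Then $q$ is the Hopf differential of a quasiconformal harmonic diffeomorphism from $\Omega$ onto $\mathbb H^2$. Its function $u$ satisfies $u\ge\log\rho_\Omega$, and is the unique solution of the equation in (2) for which $u-\log\rho_\Omega$ is bounded.

Call such a map *polynomial* if its domain is a round disc and $q$ is a polynomial. It extends to a homeomorphism of closed discs.

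**Lemma 2.** *Let $\Phi:\mathbb D\to\mathbb H^2$ be a polynomial map with Hopf differential $q$, and let $H=H_{r,h}$. There is a sequence of polynomial maps on $\mathbb D$ converging to $\Phi\circ H$, uniformly on $\overline{\mathbb D}$ in the Euclidean metric and in $C^\infty_{\rm loc}(D_r)$. Their Hopf differentials converge in Lebesgue measure to $r^{-2}q(z/r)$ on $D_r$ and to $0$ on $\mathbb D\setminus D_r$.*

*Proof.* Take $Z,E,\Omega,g$ from Lemma 1(a). The map $\Psi=\Phi\circ g$ is harmonic. Its Hopf differential $q_\Psi=(q\circ g)(g')^2$ is continuous on $\overline\Omega$. Put $A=1+\sup|q_\Psi|$.

Choose three increasing sequences of compact sets.

- $E_k\subset\overline\Omega$ is a closed Jordan region, disjoint from $\partial\Omega\cap\mathbb D$, which is a neighbourhood of $E$ in $\overline{\mathbb D}$. The interiors exhaust $\Omega$.
- $E_k'$ consists of one closed subarc of each component of $\partial\Omega\cap\mathbb D$. These sets exhaust $\partial\Omega\cap\mathbb D$.
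- $E_k''$ consists of one closed Jordan region in each component of $\mathbb D\setminus\overline\Omega$. These sets exhaust $\mathbb D\setminus\overline\Omega$.

For each $k$ the three sets are disjoint and their union has connected complement. Mergelyan's theorem gives polynomials $q_k$ with
$$|q_k-q_\Psi|<1/k\ \text{ on }E_k,\qquad |q_k|>k\ \text{ on }E_k',\qquad |q_k|<1/k\ \text{ on }E_k''.$$
Let $\Phi_k$ and $u_k$ be given by Wan's theorem for $q_k$ on $\mathbb D$.

*Step 1: convergence in $\Omega$.* We have $u_k\ge\max(\log\rho,\frac12\log|q_k|)$. Points of $\partial\Omega\setminus E_k'$ are uniformly close to $S^1$ for large $k$. So the boundary values of $u_k$ on $\partial\Omega$, which are $+\infty$ on $S^1$, tend uniformly to $+\infty$.

For $0<s<1$, the bounded function $v=\log(s|g'|\rho(sg))$ solves $\Delta v=e^{2v}$, while $\Delta u_k\le e^{2u_k}$. The maximum principle gives $u_k\ge v$ for large $k$. Hence $\liminf u_k\ge\log\rho_\Omega$.

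For an upper bound, let $\rho_s\ge1$ be the hyperbolic density of $g^{-1}(D_s)$. On this domain $|q_k|\le A$ for large $k$. At a maximum point of $u_k-\log\rho_s$, (2) gives $e^{2u_k}\le\rho_s^2+A$. Hence $e^{2u_k}\le(1+A)\rho_s^2$ throughout $g^{-1}(D_s)$.

By elliptic estimates, $(u_k)$ is precompact in $C^\infty_{\rm loc}(\Omega)$. Every limit solves the equation for $q_\Psi$ and differs boundedly from $\log\rho_\Omega$. So it is the function $u$ of $\Psi$. The pullback metrics therefore converge smoothly to that of $\Psi$. After postcomposing with isometries, $\Phi_k(0)=\Phi(0)$ and $\Phi_k\to\Psi$ in $C^\infty_{\rm loc}(\Omega)$.

*Step 2: uniform convergence on $E$.* In a fixed small neighbourhood of each $\xi\in E\cap S^1$ we have $|\mu_{\Phi_k}|\le A/\rho^2\le\frac12$. By reflection in $S^1$, the $\Phi_k$ extend to $3$-quasiconformal embeddings of a fixed disc containing $\xi$. These omit $\Phi(0)$ and its reflection, so they are equicontinuous [LV]. With Step 1, this shows $\Phi_k\to\Psi$ uniformly on $E$.

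*Step 3: the remaining cells.* Let $J$ be a closed arc between consecutive points of $Z$. The cell $H^{-1}(J)$ is separated from $0$ by a crosscut of $\mathbb D$ contained in $E$. Suppose $Z$ is fine, $\eta$ is small and $k$ is large. Then $\Phi_k$ maps this crosscut into a small neighbourhood of the short arc $\Phi(J)$. Since $\Phi_k$ is a homeomorphism and $\Phi_k(0)=\Phi(0)$, it maps the whole cell close to $\Phi(J)$.

Thus $\Phi_k$ is uniformly close to $\Phi\circ H$. Now let the gaps of $Z$ and $\eta$ tend to zero, choosing $k$ large each time. The other assertions follow from the choice of $q_k$, because $g\to z/r$ on $D_r$ and the area of $\Omega\setminus D_r$ tends to zero. ∎

*Proof of Theorem B.* Let $r_n=1-2^{-n}$. We construct polynomial maps $\Phi_n$ on $D_{r_n}$, starting with $\Phi_1(z)=2z$. Let $q_n$ be their Hopf differentials and $\varphi_n$ their boundary maps, regarded as circle maps. Put
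$$J_n=\int_{D_{r_n}}\min(\rho^2,|q_n|)\,dx\,dy,$$
so that $J_1=0$.

Given $\Phi_n$ and a small $\delta_n\in(0,2^{-n})$, choose $h$ with $\|\varphi_n\circ h-\varphi\|<\delta_n$. Apply Lemma 2 to $\Phi_n(r_n\,\cdot)$ with $r=r_n/r_{n+1}$, and rescale to $D_{r_{n+1}}$. This gives $\Phi_{n+1}$ such that:

1. $|\Phi_{n+1}(z)-\Phi_n(r_nH(z/r_{n+1}))|<\delta_n$ on $\overline D_{r_{n+1}}$;
2. $\|\Phi_{n+1}-\Phi_n\|_{C^2(\overline D_{r_{n-1}})}<\delta_n$;
3. $J_{n+1}<J_n+2^{-n-1}\varepsilon$.

Property 3 follows from convergence in measure, because $\rho$ is bounded on $D_{r_{n+1}}$. Property 1 gives $|\Phi_{n+1}-\Phi_n|<\delta_n$ on $\overline D_{r_n}$, and $\|\varphi_{n+1}-\varphi\|<2\delta_n$ for a suitable lift.

Being an embedding of a closed disc into $\mathbb D$ is a $C^1$-open condition. So if the $\delta_n$ are successively chosen small enough, the $\Phi_n$ converge in $C^2_{\rm loc}$ to an injective harmonic local diffeomorphism $\Phi:\mathbb D\to\mathbb D$.

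By property 1 and (1), $|\Phi(z)-\varphi(z/|z|)|\to0$ uniformly on $r_n\le|z|\le r_{n+1}$ as $n\to\infty$. So $\Phi$ extends continuously by $\varphi$. It is therefore proper, hence onto, and is a homeomorphism of $\overline{\mathbb D}$.

Finally, $\rho_{D_{r_n}}\ge\rho$, so (2) gives $|\mu_{\Phi_n}|\rho^2\le\min(\rho^2,|q_n|)$. Fatou's lemma yields $\int|\mu_\Phi|\rho^2\le\varepsilon/2$. Since $|\mu_\Phi|<1$, the same bound holds for every $p\ge1$. ∎

## 5. Flat surfaces with prescribed boundary correspondence

This section involves only conformal geometry.

### 5.1 The surfaces

The *dyadic arcs of generation $k\ge0$* are the arcs $[j/(3\cdot2^k),(j+1)/(3\cdot2^k)]\subset\mathbb T$. Their endpoints are the *dyadic points*. Write $k(I)$ for the generation of $I$, and $\hat I$ for its parent.

Fix $t_*\in\mathbb Z+\frac12$ with $t_*>10$, and fix real numbers $s_I$, the *shears*, with
$$|s_I|\le T_I^0/4,\qquad T_I^0:=\tfrac12e^{t_*+k(I)}.\tag{3}$$

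A *schedule* assigns a splitting time $t_I\in\mathbb Z+\frac12$ to each dyadic arc, with $t_I=t_*$ in generation $0$ and $t_I\ge t_{\hat I}+1$ otherwise. In generation $0$ we put $t_{\hat I}=-\infty$. Set $T_I=e^{t_I}-e^{t_{\hat I}}$. Then
$$T_I\ge T_I^0,\qquad \sum_{J\supseteq I}T_J=e^{t_I}\le2T_I.\tag{4}$$

For each $I$ take the strip $Q_I=\mathbb R\times[0,T_I]$, with coordinates $(x,y)$. Divide its bottom into left and right rays at $x=0$, and its top at $x=s_I$. Glue rays isometrically as follows.

- The top left ray of $Q_I$ is glued to the bottom left ray of its left child.
- The top right ray of $Q_I$ is glued to the bottom right ray of its right child.
- The two remaining bottom rays of the children are glued to each other.
- In generation $0$, each bottom right ray is glued to the bottom left ray of the next strip, cyclically.

The result is a simply connected flat surface $S$, which we regard as a Riemann surface. It has a cone point $v_I$ on the top of each $Q_I$, and a root cone point $v_*$. All cone angles are $3\pi$. In generation $0$, $v_{\hat I}$ means $v_*$.

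Let $S^0$ be the surface with the same schedule and zero shears. We identify $S^0$ with $S$ through the $2$-quasiconformal homeomorphism
$$(x,y)\mapsto\big(x+s_I\min(y/T_I^0,1),\,y\big)\quad\text{on }Q_I.$$

In $S^0$, for $I=[a,b]$, assign the half $x\le0$ of $Q_I$ to $a$ and the half $x\ge0$ to $b$. The half-strips assigned to a dyadic point $a$ form a closed Euclidean half-plane $W_a$. We call $a$ a *label* of each point of $W_a$. Every point of $Q_I$ has an endpoint of $I$ among its labels.

Let $p_0=(0,e^{t_*}/2)\in Q_{[0,1/3]}\subset S$. Derivatives on $S$ are measured in its flat metric.

**Proposition 3.** *There is $c>0$, depending only on $t_*$ and the shears, with the following property. For every monotone map $m$ there are a schedule and a biholomorphism $U:S\to\mathbb D$, with $U(v_*)=0$ and $|U'(p_0)|\ge c$, such that*
$$U(p_j)\to\xi\in S^1,\quad p_j\in W_{a_j}\qquad\Longrightarrow\qquad a_j\to m(\xi).$$

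### 5.2 Cylindrical coordinates

If $a$ is the midpoint of $I$, put $t_a=t_I$ and use polar coordinates $(\varrho,\vartheta)$, $0\le\vartheta\le\pi$, on $W_a$ centred at $v_I$. For $a\in\{0,\frac13,\frac23\}$, put $t_a=-\infty$ and centre the coordinates at $v_*$. The ray $\vartheta=\pi/2$ is the *midline* of $W_a$.

The functions $t=\log(\varrho+e^{t_a})$ agree on common boundaries, by the definition of $T_I$. They define a function $t$ on $S$ with compact sublevel sets. The flat metric of $S^0$, multiplied by $e^{-2t}$, is
$$dt^2+(1-e^{t_a-t})^2\,d\vartheta^2\quad\text{on }W_a.\tag{5}$$
For an integer $n\ge1$, the piece $\{t\le n\}$, with its labels and both conformal structures, depends only on the splittings before time $n$.

An arc $I$ is *alive* at time $n$ if $t_{\hat I}<n<t_I$. The $N_n$ arcs alive at time $n$ partition $\mathbb T$, and we number them in order starting from the point $0$. The midlines belonging to their endpoints cut $\{t\ge n\}$ into $N_n$ *sectors*. All labels of points in the $j$th sector lie in the $j$th alive arc.

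The curve $\Gamma_n=\{t=n\}$ consists of $N_n$ semicircles. Let $\omega_n:\Gamma_n\to\mathbb T$ be the total angle measured from the midline of $W_0$, divided by $\pi N_n$. The $j$th sector meets $\Gamma_n$ where $\omega_n\in[(j-1)/N_n,j/N_n]$. We orient $S$ by the ordered pair (time, angle).

**Lemma 4.** *Let $M\ge1$ be an integer. Suppose the first $j$ arcs alive at time $n$ have been divided into a total of $k_j$ arcs at time $n+M$. Let $\nu$ be the piecewise linear circle homeomorphism interpolating $\nu(j/N_n)=k_j/N_{n+M}$. Then there is a $K(M)$-quasiconformal homeomorphism*
$$\{n\le t\le n+M\}\to[0,1/N_n]\times\mathbb T$$
*equal to $(0,\omega_n)$ on $\Gamma_n$ and to $(1/N_n,\nu^{-1}\circ\omega_{n+M})$ on $\Gamma_{n+M}$. It maps the part in the $j$th sector to the $j$th square of side $1/N_n$. The constant $K(M)$ depends only on $M$.*

*Proof.* Consider the part of one sector with $n\le t\le n+M$, in the metric (5). In its two outer half-planes, $1-e^{t_a-t}\in[\frac13,1]$. Replace this factor by $1$ there, which is a $3$-bi-Lipschitz change.

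The resulting quadrilateral is determined by the pattern of splittings at the $M$ available times. So there are finitely many possibilities. Each is a compact piecewise smooth disc with finitely many cone points and four right-angled corners.

For each possibility fix a bi-Lipschitz map to a square that is affine in $t$ on the lateral sides and affine in total angle on the other two. These maps agree along adjacent sectors and give the required map. Passing from $S^0$ to $S$ multiplies the dilatation by at most $2$. ∎

Put $K_0=K(1)$. If during a unit step no alive arc splits, or every alive arc splits, then $\nu$ is the identity. The maps for consecutive steps of these two kinds can therefore be stacked.

Call a schedule *eventually doubling* if every alive arc splits at every step after some time $n_0$. Stacking then gives a $K_0$-quasiconformal map
$$\Theta:\{t\ge n_0\}\to[-2/N_{n_0},0)\times\mathbb T,\qquad \Theta|_{\Gamma_n}=(-2/N_n,\omega_n).$$
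So there is a biholomorphism $U:S\to\mathbb D$ with $U(v_*)=0$, and $U\circ\Theta^{-1}$ extends homeomorphically to the outer boundary circle.

Let $\ell$ be the piecewise linear homeomorphism taking $[(j-1)/N_n,j/N_n]$ to the $j$th alive arc. It is the same for all $n\ge n_0$. Define a circle homeomorphism $\lambda$ by
$$\lambda\big(U\circ\Theta^{-1}(0,\theta)\big)=\ell(\theta).\tag{6}$$
By the description of sectors, the labels of $p$ tend to $\lambda(\xi)$ when $U(p)\to\xi\in S^1$. We call $(S,U,\lambda)$ a *stage*.

### 5.3 Changing the boundary correspondence

**Lemma 5.** *Let $(S,U,\lambda)$ be a stage, and let $m$ be monotone with $\|\lambda-m\|<\epsilon$. For every sufficiently large integer $\tau$ and every $\delta\in(0,\frac12)$, there is a stage $(\tilde S,\tilde U,\tilde\lambda)$ with the same splittings before time $\tau$ such that:*

1. *$|\tilde U-U|<\delta$ on $\{t\le\tau\}$;*
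2. *every label of every $p\in\tilde S$ with $t(p)\ge\tau$ is within $2\epsilon$ of $m(\arg\tilde U(p))$;*
3. *$\|\tilde\lambda-m\|<\delta$ for a suitable lift.*

*Proof.* Take $\tau\ge n_0$ so large that on $\{t\ge\tau\}$ we have $|U|>\frac12$ and all labels are within $\epsilon/2$ of $\lambda(\arg U)$. Choose a smooth diffeomorphism $h$ with $\|\lambda\circ h-m\|<\min(\epsilon,\delta/2)$.

We will choose a small $\eta>0$ and, last of all, a large integer $n$. Below, $o(1)$ denotes a quantity that tends uniformly to zero with $\eta$, provided $n$ is large enough in terms of all earlier choices.

*Step 1: smoothing the boundary coordinate.* For an integer $b>\tau$, the measurable Riemann mapping theorem gives a homeomorphism $V:S\to\mathbb D$ that is conformal on $\{t<b\}$ and for which $V\circ\Theta^{-1}$ is conformal on $\Theta(\{t>b\})$. Normalize the $K_0$-quasiconformal map $V\circ U^{-1}$ to fix $0$ and $1$. By (Q), we can fix $b$ so large that
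$$|V-U|<\eta\ \text{ on }S,\qquad |V|>1-\eta\ \text{ on }\{t\ge b\}.$$
By Schwarz reflection, $\theta\mapsto V\circ\Theta^{-1}(0,\theta)$ is an analytic diffeomorphism.

*Step 2: the welding.* Put $r=1-\eta$ and $H=H_{r,h}$. Take $g,G,L,\hat g$ from Lemma 1(b). Define a smooth circle diffeomorphism $\alpha$ by
$$G(0,\alpha(\theta))=g^{-1}\circ V\circ\Theta^{-1}(0,\theta).\tag{7}$$
After rotating the cylinder, $\alpha(0)=0$. Fix integers $\kappa\ge1/\min\alpha'$ and $M\ge1+\kappa\max\alpha'$.

*Step 3: the new schedule.* Let $n>b$, $N=N_n$ and $k_j=\lfloor\kappa N\alpha(j/N)\rfloor$. Then $1\le k_j-k_{j-1}\le M$ and $k_N=\kappa N$. Define $\tilde S$ as follows.

- Follow the old schedule until time $n$.
- During $[n,n+M]$, divide the $j$th alive arc into $k_j-k_{j-1}$ arcs.
- Make no splittings for the next $\lfloor L\kappa N\rfloor$ steps.
- Afterwards, split every alive arc at every step.

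*Step 4: a quasiconformal map $Y:\tilde S\to\mathbb D$.* On $\{t\le n\}$ put $Y=g^{-1}\circ V$.

On the transition zone $\{n\le t\le n+M\}$, start with the map of Lemma 4. The homeomorphism $\alpha^{-1}\circ\nu$ is bi-Lipschitz and $O(1/N)$-close to the identity, with constants independent of $n$. Hence
$$(y,\theta)\mapsto\big(y,\,(1-Ny)\theta+Ny\,\alpha^{-1}(\nu(\theta))\big)$$
is bi-Lipschitz on $[0,1/N]\times\mathbb T$, uniformly in $n$. Compose with this map, and then with $y\mapsto2y-2/N$. We obtain a map of the transition zone onto $[-2/N,0]\times\mathbb T$ with boundary values $(-2/N,\omega_n)$ and $(0,\alpha^{-1}\circ\omega_{n+M})$. Let $Y$ be this map followed by $g^{-1}\circ V\circ\Theta^{-1}$.

On $\{t\ge n+M\}$, stacking gives a $K_0$-quasiconformal map onto a cylinder of height $(\lfloor L\kappa N\rfloor+2)/(\kappa N)$. This height tends to $L$ as $n\to\infty$. Rescale the height to $L$ and apply $G$ to define $Y$.

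The three definitions agree on $\Gamma_n$ and, by (7), on $\Gamma_{n+M}$. So $Y$ is a quasiconformal homeomorphism with these properties:

- It is conformal on $\{t<b\}$. The image of this set contains $D_{1-3\eta}$, since $|\hat g-H|<\eta$.
- For large $n$ it is $2K_0$-quasiconformal outside the transition zone.
- On the transition zone its dilatation is bounded independently of $n$. The image of that zone has area tending to $0$ as $n\to\infty$.

*Step 5: straightening.* Write the uniformization of $\tilde S$ as $\tilde U=\chi\circ Y$, where $\chi$ is quasiconformal and fixes $0,1$. Factor $\chi=\chi_1\circ\chi_2$ into normalized maps, where $\chi_2$ has the Beltrami coefficient of $\chi$ on the image of the transition zone and is conformal elsewhere.

By (Q), $\chi_2\to\mathrm{id}$ as $n\to\infty$. For large $n$, the map $\chi_1$ is $2K_0$-quasiconformal and is conformal on $D_{1-4\eta}$. Since $K_0$ is universal, a second application of (Q) gives
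$$\tilde U=Y+o(1).\tag{8}$$

*Step 6: the conclusions.* For $t(p)\le n$ we have $\hat g(Y(p))=V(p)$, so
$$|H(Y(p))-U(p)|<2\eta.\tag{9}$$
On the compact set $\{t\le\tau\}$, for small $\eta$ this forces $H\circ Y=Y/r$. Conclusion 1 follows from (8) and (9).

If $\tau\le t(p)\le n$, then (9) and the choice of $\tau$ show that the labels of $p$ are within $\epsilon/2+o(1)$ of $\lambda(\arg H(Y(p)))$.

Now suppose $t(p)\ge n$, and $p$ lies in the $j$th sector of time $n$. Its labels lie in $\ell([(j-1)/N,j/N])$. Moreover,
$$\hat g(Y(p))=V\circ\Theta^{-1}(y,\theta)\quad\text{with}\quad |y|+|\theta-j/N|=O(1/N).$$
In the transition zone this holds by construction. Beyond it, $Y(p)=G(y',\theta')$ with $\theta'\in[k_{j-1}/(\kappa N),k_j/(\kappa N)]$, and the claim follows from (7). By (6), the labels of $p$ are therefore within $o(1)$ of $\lambda(\arg H(Y(p)))$.

In both cases $|Y(p)|\ge\frac14$ for small $\eta$. Conclusion 2 now follows from (1), (8) and the uniform continuity of $m$.

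Finally, let $Y(p)\to\xi\in S^1$, where $H(\xi)=h(\xi)$. The last label estimate gives $\tilde\lambda(\chi(\xi))=\lambda(h(\xi))+o(1)$. Since $\chi=\mathrm{id}+o(1)$ and $\|\lambda\circ h-m\|<\delta/2$, conclusion 3 follows. ∎

*Proof of Proposition 3.* Start with a fixed stage $(S_1,U_1,\lambda_1)$ for the schedule $t_I=t_*+k(I)$. Obtain stage $j+1$ from stage $j$ by Lemma 5, with $\delta_j=2^{-j}\delta_0$. For $j\ge2$ we may use $\epsilon=\delta_{j-1}$.

Choose the times $\tau_j$ increasing and so large that all arcs of generation at most $j$ split before $\tau_j$, and $|U_j|>1-2^{-j}$ on $\Gamma_{\tau_j}$. The schedules stabilize to a schedule whose surface $S$ agrees with $S_j$ on $\{t\le\tau_j\}$.

The $U_j$ converge locally uniformly to a holomorphic map $U$, with $U(v_*)=0$ and $\min_{\Gamma_{\tau_j}}|U|\to1$. So $U$ is nonconstant, maps into $\mathbb D$, and is injective by Hurwitz's theorem. The Jordan domains $U(\{t<\tau_j\})$ contain $0$ and their boundaries tend to $S^1$. Hence $U$ is onto.

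On $\{\tau_j\le t\le\tau_{j+1}\}$ we have $|U-U_{j+1}|\le\delta_j$. For $j\ge2$, the labels there are within $2\delta_{j-1}$ of $m(\arg U_{j+1})$. This proves the assertion about labels.

For $\delta_0$ small, Cauchy's estimate gives $|U'(p_0)|\ge\frac12|U_1'(p_0)|=:c$. ∎

## 6. Harmonic ideal triangles

From now on $X$ is as in Theorem A, so it is a $\mathrm{CAT}(-1)$ space. Fix $o\in X$. Let $b_\xi$ be the Busemann function of $\xi\in\partial X$ that vanishes at $o$ and decreases towards $\xi$. It is convex and $1$-Lipschitz.

For $\xi\ne\xi'$, the function $b_\xi+b_{\xi'}$ attains its minimum exactly on the geodesic joining $\xi$ to $\xi'$. The minimum is $-2(\xi|\xi')$, where $(\xi|\xi')\ge0$ is the Gromov product. The function $d_o(\xi,\xi')=e^{-(\xi|\xi')}$ is a metric inducing the topology of $\partial X$ [Bo].

Let $\xi_i$, $i\in\mathbb Z/3$, be distinct ideal points. Put
$$\beta_i=b_{\xi_i}+(\xi_i|\xi_{i-1})+(\xi_i|\xi_{i+1})-(\xi_{i-1}|\xi_{i+1}).\tag{10}$$
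Then $\beta_{i-1}+\beta_i\ge0$, with equality exactly on the geodesic $\gamma_i$ from $\xi_{i-1}$ to $\xi_i$. The *canonical parametrization* of this side is given by
$$\beta_{i-1}(\gamma_i(x))=x,\qquad\beta_i(\gamma_i(x))=-x.$$
Applying $\mathrm{CAT}(-1)$ comparison to finite triangles with vertices tending to the $\xi_i$ gives
$$d(\gamma_i(x),\gamma_{i+1}(-x))\le e^{-x}\qquad(x\ge0),\tag{11}$$
since this holds for an ideal triangle in $\mathbb H^2$.

Let $P_1,P_2,P_3$ be closed upper half-planes with coordinate $\zeta=x+iy$. For $x\ge0$, glue $x\in\partial P_i$ to $-x\in\partial P_{i+1}$. The result is a flat cone $P$ of angle $3\pi$. It is conformally $\mathbb C$, with coordinate $z=\zeta^{2/3}$.

**Lemma 6.** *There is a harmonic map $F:P\to X$ such that*
$$d(F(x,y),\gamma_i(x))\le Ce^{-(|x|+y)/4}\quad\text{on }P_i,$$
*where $C$ is a universal constant.*

*Proof.* All constants in this proof are universal.

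*Step 1: a comparison map.* On the ray shared by $P_i$ and $P_{i+1}$, let $F^0=\gamma_i(x)$ for $x\ge1$. For $0\le x\le1$, let $F^0$ run at constant speed along the geodesic from $\gamma_1(0)$ to $\gamma_i(1)$. On $P_i$ put $F^0=\gamma_i(x)$ for $y\ge1$, and interpolate geodesically in $y$ for $0\le y\le1$.

By convexity of distance and (11), $|F^0_x|\le1$ outside $[-1,1]\times[0,1]$, and $|F^0_x|\le2$ inside. Also $|F^0_y|\le Ce^{-|x|}\mathbf 1_{\{y\le1\}}$.

Let $\Sigma_R$ be the union of the three rectangles $[-R,R]\times[0,R]\subset P_i$, with $R$ large. Then $\int_{\Sigma_R}|dF^0|^2\le|\Sigma_R|+C$. By convexity of horoballs, in $P_i$ we have $\beta_{i-1}(F^0)\le-R$ on $x=-R$, and $\beta_i(F^0)\le-R$ on $x=R$.

*Step 2: energy estimates.* Let $f=f_R$ minimize energy on $\Sigma_R$ with boundary values $F^0$. In $P_i$ put
$$e_i(y)=\int_{-R}^R|f_x|\,dx-2R.$$
Busemann functions are $1$-Lipschitz, so for $-R\le x\le x'\le R$,
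$$0\le\beta_{i-1}(f(x,y))+\int_x^{x'}|f_x(s,y)|\,ds+\beta_i(f(x',y))\le e_i(y).\tag{12}$$
Expanding the square gives
$$\int_{\Sigma_R}\big((|f_x|-1)^2+|f_y|^2\big)+2\sum_i\int_0^Re_i(y)\,dy=\int_{\Sigma_R}|df|^2-|\Sigma_R|\le C.\tag{13}$$
Every term on the left is nonnegative. Thus the energy of $f$ on any subset is at most twice its area plus $C$.

By (H3), the $f_R$ are locally uniformly Lipschitz in the coordinate $z$. Their oscillation on $\{|\zeta|\le3\}$ is at most $C$.

For each $i$, (13) gives $y_i\in(0,1)$ with $e_i(y_i)\le C$. By (12) with $x=x'=0$ and the oscillation bound, all three sums $\beta_{i-1}+\beta_i$ lie in $[0,C]$ at $f_R(0)$. Hence $|\beta_i(f_R(0))|\le C$ for every $i$.

Closed horoballs with distinct centres have compact intersection. So a subsequence of $f_R$ converges smoothly on compact sets to a harmonic map $F:P\to X$. By (13) and (H3),
$$\int_P\big((|F_x|-1)^2+|F_y|^2\big)\le C,\qquad |dF|\le C\ \text{ on }\{|\zeta|\ge2\}.\tag{14}$$

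*Step 3: the Hopf differential.* Put $Q=|F_x|^2-|F_y|^2-2i\langle F_x,F_y\rangle$. The differential $Q\,d\zeta^2=\frac94zQ\,dz^2$ is holomorphic on $\mathbb C$. So $Q-1$ has a Laurent expansion in the powers $z^j$ with $j\ge-1$.

By (14), $Q-1$ is square-integrable near infinity for the flat area form $\frac94|z|\,dA_z$. None of these powers is square-integrable there, and they are orthogonal on circles. Hence $Q\equiv1$. That is,
$$F_x\perp F_y,\qquad |F_x|^2=1+|F_y|^2.$$

*Step 4: exponential decay.* Away from the apex, the function $w=|F_y|^2$ is well defined and smooth. Differentiating the harmonic map equation in $y$ and using the curvature bound gives
$$\tfrac12\Delta w\ge|\nabla F_y|^2+|F_x\wedge F_y|^2\ge w.$$
A point $\zeta_0$ with $|\zeta_0|>2$ is the centre of a Euclidean disc of radius $|\zeta_0|-2$ on which $w\le C$. On this disc compare $w$ with a multiple of $\cosh(x-x_0)\cosh(y-y_0)$, which solves $\Delta v=2v$. We get $w(\zeta_0)\le Ce^{-|\zeta_0|}$. Thus $|F_y|\le Ce^{-(|x|+y)/4}$ for $|\zeta|\ge2$.

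Integrate in $y$, and use the oscillation bound near the apex. We obtain curves $c_i$ with
$$d(F(x,y),c_i(x))\le Ce^{-(|x|+y)/4}\quad\text{on }P_i.\tag{15}$$

*Step 5: identifying $c_i$.* Fix $x\le x'$. By (12), (13) and Fatou's lemma, the middle expression in (12), evaluated for $F$, is nonnegative and integrable over $y\in(0,\infty)$. Since $|F_x|\to1$, it converges as $y\to\infty$, and the limit must be zero:
$$\beta_{i-1}(c_i(x))+(x'-x)+\beta_i(c_i(x'))=0.$$
Taking $x=x'$ shows that $c_i$ lies on $\gamma_i$. The general case then gives $c_i(x)=\gamma_i(x+a_i)$ for constants $a_i$.

On the ray shared by $P_i$ and $P_{i+1}$, (15) shows that $\beta_i(F)$ equals both $-x-a_i+o(1)$ and $-x+a_{i+1}+o(1)$ as $x\to\infty$. So $a_{i+1}=-a_i$. As there are three sides, all the $a_i$ vanish. ∎

## 7. Proof of Theorem A

### 7.1 Inscribing a triangulation

**Lemma 7.** *Every nonconstant continuous $\varphi:\mathbb T\to\partial X$ factors as $\varphi=\psi\circ m$, with $m$ monotone and $\psi$ continuous, so that for some $c_0>0$,*
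$$d_o(\psi(a),\psi(b))\ge c_02^{-k}\quad\text{for every dyadic arc }[a,b]\text{ of generation }k.$$

*Proof.* The points near which $\varphi$ is not locally constant form a nonempty perfect set. Let $m_0$ be the distribution function of a nonatomic probability measure with exactly this support. Then $\varphi=\psi_0\circ m_0$, where $\psi_0$ is continuous and constant on no arc.

We choose a point $u_a\in\mathbb T$ for each dyadic $a$, preserving cyclic order. Start with three points whose $\psi_0$-images are distinct, and let $c_0$ be the least distance between these images.

Suppose $[a,b]$ has generation $k$ and the images of $u_a,u_b$ are at least $c_02^{-k}$ apart. Call a point of $[u_a,u_b]$ *admissible* if its image is at least $c_02^{-k-1}$ from both endpoint images. The admissible set is compact. It is nonempty, because some point has image equidistant from the two. To the midpoint of $[a,b]$ assign an admissible point closest to the midpoint of $[u_a,u_b]$.

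The chosen points are dense. Otherwise, some nested sequence of the arcs $[u_a,u_b]$ decreases to a nondegenerate arc $[u',u'']$ with no chosen point in its interior. The image of its middle third is a nondegenerate continuum. So the middle third contains a point whose image differs from both $\psi_0(u')$ and $\psi_0(u'')$. This point is admissible in all large generations. The selection rule then puts a chosen point in $(u',u'')$, a contradiction.

Thus $a\mapsto u_a$ extends to a homeomorphism $u$ of $\mathbb T$. Take $\psi=\psi_0\circ u$ and $m=u^{-1}\circ m_0$. ∎

Associate to $v_*$ the ideal triangle $(\psi(0),\psi(\frac13),\psi(\frac23))$. If $I=[a,b]$ has midpoint $a'$, associate to $v_I$ the triangle $(\psi(a),\psi(a'),\psi(b))$. Each triangle has distinct vertices.

Let $\gamma_I$ be the geodesic from $\psi(a)$ to $\psi(b)$, with its canonical parametrization as a side of the triangle of $v_{\hat I}$. As a side of the triangle of $v_I$, it has the opposite direction and canonical parametrization $x\mapsto\gamma_I(s_I-x)$. This defines the shear $s_I$.

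By Lemma 7, the Gromov products in these two triangles are $O(k(I)+1)$. So (10) gives $|s_I|\le C_\psi(k(I)+1)$. We can therefore choose $t_*$ so that (3) holds.

Apply Proposition 3 to these shears and to $m$, obtaining $U:S\to\mathbb D$. In what follows, constants may depend on $\psi$ and $t_*$, but not on $m$ or the schedule.

### 7.2 An approximate solution

The three strips adjacent to a cone point $v$ form a subset of the cone $P$. For $v=v_I$, the strip $Q_I$ is placed in $P$ by the coordinates $(s_I-x,T_I-y)$. Let $F_v$ be the harmonic map on these three strips given by Lemma 6 for the triangle of $v$. On $Q_I$,
$$\begin{aligned}d(F_{v_{\hat I}},\gamma_I(x))&\le Ce^{-(|x|+y)/4},\\ d(F_{v_I},\gamma_I(x))&\le Ce^{-(|x-s_I|+T_I-y)/4}.\end{aligned}\tag{16}$$

Put $y'=y-T_I/2$, and let $B_I=\{|y'|\le2\}\subset Q_I$ be the middle band. Since $|s_I|\le T_I/4$, there is a constant $C_1$ with
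$$d(F_{v_{\hat I}},F_{v_I})\le E_I(x):=\frac{C_1e^{-T_I/16}}{\cosh(x/4)}\quad\text{on }B_I.\tag{17}$$

Define a locally Lipschitz map $F:S\to X$ as follows. On $Q_I$ let $F=F_{v_{\hat I}}$ for $y'\le-1$ and $F=F_{v_I}$ for $y'\ge1$, and interpolate geodesically in between. By (16),
$$d(F(x,y),\gamma_I(x))\le C\quad\text{on }Q_I.\tag{18}$$
Let $\mathcal E=\sum_IE_I\mathbf 1_{B_I}$.

**Lemma 8.** *There is a continuous function $\Pi$ on $S$ with $0\le\Pi\le C$ and $\Delta\Pi=-\mathcal E$ in the sense of distributions.*

*Proof.* With $dA$ the flat area form, put
$$\Pi(p)=\frac1{2\pi}\int_S\log\frac2{|U(p)-U(p')|}\,\mathcal E(p')\,dA(p').$$
The kernel is positive and $\mathcal E$ is locally bounded, so it suffices to bound this integral uniformly.

By (3) and (4), a point $(x,y)\in B_I$ can be joined to $p_0$ by a path of length at most $C(T_I+|x|)$ that stays at distance at least $1$ from the cone points. The path runs through the strips of the ancestors of $I$. Since $U$ is univalent, Koebe's distortion theorem gives $|\nabla\log|U'||\le4$ along it. As $|U'(p_0)|\ge c$,
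$$|U'(x,y)|\ge e^{-C(T_I+|x|)}\quad\text{on }B_I.$$

Tile $B_I$ by unit squares, and let $B$ be one with centre at abscissa $x_B$. It lies well inside a Euclidean disc in $Q_I$. So Koebe's theorem also gives
$$|U(p')-U(p'')|\ge e^{-C(T_I+|x_B|)}|p'-p''|\qquad(p',p''\in B).$$
Given $p\in S$, choose $p''\in B$ minimizing $|U(p)-U(p'')|$. Then $|U(p)-U(p')|\ge\frac12|U(p')-U(p'')|$ for all $p'\in B$. Therefore
$$\int_B\log\frac2{|U(p)-U(p')|}\,dA(p')\le C(T_I+|x_B|).$$

Summing with the weights in (17) gives $\Pi\le C\sum_IT_Ie^{-T_I/16}$. This is bounded independently of the schedule, since generation $k$ has $3\cdot2^k$ arcs, each with $T_I\ge\frac12e^{t_*+k}$. ∎

### 7.3 The harmonic map

Exhaust $S$ by the discs $U^{-1}(D_r)$, $r<1$. On each, let $f_r$ be the harmonic map with boundary values $F$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Define a function $\mathcal D$ on the domain of $f_r$. Outside the bands put $\mathcal D=d(f_r,F)$. On $B_I$ put
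$$\mathcal D=\max\Big\{d(f_r,F_{v_{\hat I}})-\chi(y')E_I(x),\ \ d(f_r,F_{v_I})-\chi(-y')E_I(x)\Big\}.$$
By (17), this maximum equals $d(f_r,F)$ where $1\le|y'|\le2$. So $\mathcal D$ is continuous, and $|\mathcal D-d(f_r,F)|\le C$ everywhere.

The distances between harmonic maps occurring here are subharmonic by (H2). Also $|\Delta(\chi(\pm y')E_I)|\le C_2E_I$ for a constant $C_2$. Hence $\mathcal D-C_2\Pi$ is locally either subharmonic or a maximum of two subharmonic functions. It is therefore subharmonic.

Its boundary values are at most $C$. The maximum principle and Lemma 8 give $d(f_r,F)\le C$, independently of $r$. By (H3), a subsequence converges as $r\to1$ to a harmonic map $f:S\to X$ with
$$d(f,F)\le C.\tag{19}$$

### 7.4 Boundary values

Suppose $U(p_j)\to\xi\in S^1$. Write $p_j=(x_j,y_j)\in Q_{I_j}$, and let $a_j$ be an endpoint of $I_j$ that is a label of $p_j$. Proposition 3 gives $a_j\to m(\xi)$. By (18) and (19), $f(p_j)$ is within bounded distance of $\gamma_{I_j}(x_j)$.

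Every subsequence has a further subsequence of one of two kinds.

- *The generation of $I_j$ tends to infinity.* Then both endpoints of $\gamma_{I_j}$ tend to $\psi(m(\xi))$. So the entire geodesics converge to this point in $\overline X$.
- *The arc $I_j=I$ and its endpoint $a_j=m(\xi)$ are fixed.* Since $p_j$ leaves every compact set, $x_j$ tends to the end of the strip assigned to that endpoint. So $\gamma_I(x_j)\to\psi(m(\xi))$.

In both cases $f(p_j)\to\psi(m(\xi))=\varphi(\xi)$. Harmonicity is conformally invariant in dimension two, so $f\circ U^{-1}$ is a harmonic extension of $\varphi$.

### 7.5 Non-uniqueness and constant data

By (19), this extension sends $0$ into a compact set $\mathcal K\subset X$ that does not depend on $m$.

Let $A$ be any automorphism of $\mathbb D$. Apply the construction to $\varphi\circ A=\psi\circ(m\circ A)$, and precompose the result with $A^{-1}$. This gives a harmonic extension of $\varphi$ sending $A(0)$ into $\mathcal K$. Every harmonic extension is proper, and $A(0)$ is an arbitrary point of $\mathbb D$. So there are infinitely many extensions.

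Finally, suppose the curvature is pinched and $f$ is a harmonic extension of a constant $\xi$. By Anderson [An], there is a closed convex set $\mathcal C\subset X$ that omits $f(0)$ and contains all points of $X$ in some neighbourhood of $\xi$. The function $d(f,\mathcal C)$ is subharmonic, vanishes near $S^1$, and is positive at $0$. This contradicts the maximum principle, and Theorem A is proved. ∎
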